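# Stability of the entropic uncertainty relation and power-law wave packets

Claude

*Autonomous unpublished manuscript*

The excess of the total position and momentum entropy over its lower bound is shown to control the squared trace distance from the Gaussian minimizers. The inequality holds for every wave packet with finite entropies and has an explicit constant independent of the dimension. Near the lower bound its coefficient is 4, which is optimal and is asymptotically attained by the power-law wave packets. For these packets, the total entropy is proved to decrease strictly with the exponent in every dimension, and its exact rate of convergence is found.

PACS: 03.65.-w, 03.65.Ta, 03.67.-a

A wave packet with a slowly decaying tail can have infinite variance and finite entropy. Its uncertainty is then described by the entropic relation of Hirschman, Beckner, and Bialynicki-Birula and Mycielski [1-3], in which only Gaussians give equality [4]. Abe, Martínez, Pennini and Plastino [5] evaluated the total entropy of one-dimensional power-law packets. Their plots indicate that it decreases to the lower bound as the exponent grows, which they regarded as a further example of asymptotic saturation besides the Gaussians. Zozor and Vignat [6] later proved that the entropy *per degree of freedom* of such packets tends to its bound in high dimension, and observed that this need not involve any approach to a Gaussian.

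These examples raise a general question: must a state that nearly saturates the relation be nearly Gaussian? Christ [7] proved the corresponding statement for the Hausdorff-Young inequality. His constants depend on the dimension and on the Lebesgue exponent, and are not controlled in the limit that yields the entropic relation. Kim [8] showed that the entropic statement fails in certain weighted norms and left the unweighted case open. The question has recently been posed again by Massoulié [9]. Stability is known for the Wehrl entropy bound [10] and for the logarithmic Sobolev inequality [11]. The latter result does not settle the question, because the logarithmic Sobolev deficit is larger than the entropic one [12].

In this Letter, we answer the question affirmatively, with the optimal power of the distance, the optimal asymptotic coefficient, and no dependence on the dimension. We also prove the monotonicity observed in Ref. [5], and we show that the power-law packets are asymptotically extremal for the improved relation.

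We work in $\mathbb R^n$ with $\hbar=1$ and $\tilde\Phi(p)=(2\pi)^{-n/2}\int dx\,e^{-ip\cdot x}\Phi(x)$. The power-law packet and its momentum representation are [5,6]

$$\phi_\alpha(x)=C_\alpha(1+|x|^2)^{-\alpha/2},\qquad \alpha>n/2, \tag{1}$$

$$\tilde\phi_\alpha(p)=\tilde C_\alpha|p|^\nu K_\nu(|p|),\qquad \nu=(\alpha-n)/2, \tag{2}$$

where $C_\alpha,\tilde C_\alpha>0$ are normalization constants and $K_\nu$ is the modified Bessel function.

More generally, let $\Phi$ be any normalized wave packet for which the integrals

$$S_X[\Phi]=-\int dx\,|\Phi|^2\ln|\Phi|^2,\qquad S_P[\Phi]=-\int dp\,|\tilde\Phi|^2\ln|\tilde\Phi|^2 \tag{3}$$

converge absolutely. No moments are assumed. The entropic uncertainty relation [2,3] reads

$$\delta[\Phi]\equiv S_X[\Phi]+S_P[\Phi]-n(1+\ln\pi)\ge0. \tag{4}$$

Equality holds for the packets

$$G(x)=\left(\frac{\det A}{\pi^n}\right)^{1/4}\exp\left[-\tfrac12(x-x_0)\cdot A(x-x_0)+ip_0\cdot x\right], \tag{5}$$

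with $A$ real, symmetric and positive definite. The trace distance from $\Phi$ to this family is

$$d[\Phi]=\Big(1-\sup_G|\langle G|\Phi\rangle|^2\Big)^{1/2}=\inf_{G,\;c\in\mathbb C}\|\Phi-cG\|_{L^2}. \tag{6}$$

Both $\delta$ and $d$ are invariant under constant phases, displacements in position and momentum, and invertible linear changes of coordinates. Our results are the following, for every $n\ge1$.

(I) *With $d_*=\min\{d[\Phi],10^{-6}\}$,*

$$\delta[\Phi]\ \ge\ 4d_*^2\,(1-100\,d_*). \tag{7}$$

*In particular, since $d\le1$,*

$$S_X[\Phi]+S_P[\Phi]\ \ge\ n(1+\ln\pi)+3\times10^{-12}\,d[\Phi]^2. \tag{8}$$

(II) *Throughout the range $\alpha>n/2$,*

$$\partial_\alpha\,\delta[\phi_\alpha]<0. \tag{9}$$

(III) *As $\alpha\to\infty$ with $n$ fixed,*

$$\delta[\phi_\alpha]\sim\frac{n(n+2)}{8\alpha^2},\qquad d[\phi_\alpha]^2\sim\frac{n(n+2)}{32\alpha^2}. \tag{10}$$

*Hence neither the power 2 nor the leading coefficient 4 in Eq. (7) can be improved, in any dimension.*

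We begin with (II). Write $p$ for $|p|$, let a dot denote $p\,\partial_p$, and put

$$\lambda=-\ln(p^\nu K_\nu),\qquad \xi=-\partial_\nu\lambda,\qquad q=q_\nu=\dot\lambda=\frac{pK_{\nu-1}}{K_\nu}. \tag{11}$$

The representation $K_\nu(p)=\int_0^\infty dt\,e^{-p\cosh t}\cosh\nu t$ shows that $\ln K_\nu$ is even and convex in $\nu$. Thus $|\partial_\nu\ln K_\nu|\le\ln(K_{|\nu|+1}/K_{|\nu|})$. It follows that $\lambda,\xi,q$ are $O(|\ln p|)$ at the origin, and that they and $\dot\xi$ grow at most polynomially at infinity. The density $\tilde\phi_\alpha^2$ decays exponentially and is $O(p^{4\min(\nu,0)}\ln^2p)$ at the origin, where $n+4\nu>0$. These bounds are locally uniform in $\alpha$, and they justify the differentiations and integrations by parts below.

Since $\dot K_\nu=-(q+\nu)K_\nu$, Bessel's equation becomes

$$\dot q=q^2+2\nu q-p^2. \tag{12}$$

This equation and its derivatives in $p$ and $\nu$ give

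$$(\dot\lambda K_\nu^2)^{\displaystyle\cdot}=-(q^2+p^2)K_\nu^2,\qquad(\dot qK_\nu^2)^{\displaystyle\cdot}=-2p^2K_\nu^2,\qquad(\dot\xi K_\nu^2)^{\displaystyle\cdot}=-2qK_\nu^2 .$$

With $J[f](p)=K_\nu(p)^{-2}\int_p^\infty f(t)K_\nu(t)^2\,dt/t$, we therefore have, for every real $\nu$,

$$\dot\lambda=J[q^2+p^2],\qquad\dot q=J[2p^2],\qquad\dot\xi=J[2q]. \tag{13}$$

In particular, $\xi$, $q_\nu$ and $p^2/q_\nu=q_{1-\nu}$ increase strictly with $p$. The ratios $\dot q/\dot\xi$ and $\dot\lambda/\dot\xi$ are the averages of $p^2/q$ and $(q+p^2/q)/2$ over $(p,\infty)$ with the weight $qK_\nu^2\,dt/t$, so they too increase strictly. Hence *both $q$ and $\lambda$ are strictly convex functions of $\xi$*.

Take variances and covariances with respect to $\tilde\phi_\alpha^2$, and let $i=1,2,3$ label three independent samples. Expanding the determinants gives Andréief's identity,

$$\operatorname{Var}\xi\,\operatorname{Cov}(q,\lambda)-\operatorname{Cov}(\xi,q)\operatorname{Cov}(\xi,\lambda)=\tfrac16\big\langle\det(1,\xi_i,q_i)\,\det(1,\xi_i,\lambda_i)\big\rangle>0. \tag{14}$$

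The sign follows from strict convexity, which makes both determinants positive when $\xi_1<\xi_2<\xi_3$.

Now let $a=\partial_\alpha\phi_\alpha$ and $b=(x\cdot\nabla+n/2)\phi_\alpha$. Both are orthogonal to $\phi_\alpha$, and

$$\phi_\alpha\ln\phi_\alpha^2=2\alpha a+\text{const}\cdot\phi_\alpha,\qquad\tilde a=\tfrac12(\xi-\langle\xi\rangle)\tilde\phi_\alpha,\qquad\tilde b=(q-n/2)\tilde\phi_\alpha. \tag{15}$$

Integration by parts gives $2\int b\phi_\alpha\ln\phi_\alpha^2=n$ and $2\int\tilde b\tilde\phi_\alpha\ln\tilde\phi_\alpha^2=-n$. By Eq. (15) and Plancherel's theorem, these identities say that

$$\operatorname{Cov}(\xi,q)=2\langle a|b\rangle=\frac n{2\alpha},\qquad\operatorname{Cov}(q,\lambda)=\frac n4 .$$

In the same way,

$$\partial_\alpha S_X=-4\alpha\langle a|a\rangle=-\alpha\operatorname{Var}\xi,\qquad\partial_\alpha S_P=2\operatorname{Cov}(\xi,\lambda).$$

Thus $\partial_\alpha\delta[\phi_\alpha]$ equals $-4\alpha/n$ times the left-hand side of Eq. (14). This proves (II).

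To prove (I), we use Carlen's form [12] of Eq. (4). Let $g=\pi^{-n/4}e^{-|x|^2/2}$ and write $\Phi=gF$. From now on, $\mathrm E$, $\|\cdot\|$ and $(\cdot,\cdot)$ denote the expectation, $L^2$ norm and inner product for the measure $g^2dx$. The number operator is $N=-\frac12\Delta+x\cdot\nabla$, and $F_k$ is the component of $F$ with $N=k$. Then $\tilde\Phi=g\,WF$, where $W=(-i)^N$. Put $\operatorname{Ent}f=\mathrm E f\ln f-\mathrm Ef\ln\mathrm Ef$. Since $\langle X^2+P^2\rangle=2\langle N\rangle+n$, Eq. (4) gives

$$D(F)\equiv2(F,NF)-\operatorname{Ent}|F|^2-\operatorname{Ent}|WF|^2=\|F\|^2\,\delta\big[gF/\|F\|\big]\ge0 \tag{16}$$

whenever $(F,NF)<\infty$. We shall use three standard facts:

- $\operatorname{Ent}$ is convex and homogeneous of degree one.
- The Gibbs inequality states that $\mathrm E\,Vf\le\operatorname{Ent}f+\mathrm Ef\,\ln\mathrm Ee^V$ for $f\ge0$.
- Nelson's hypercontractive inequality [13] states that $(\mathrm E|F|^4)^{1/2}\le(F,3^NF)$.

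The proof has four steps. The first is the main estimate. Define $T(u)=\mathrm E\,|u|^2\ln(1+|u|)$. We claim that, if $(u,Nu)<\infty$ and $0<\varepsilon=\|u\|\le2\times10^{-6}$, then

$$T(u)+T(Wu)\le\sum_k(k-4)_+\|u_k\|^2+175\,\varepsilon^3. \tag{17}$$

The idea is to split $u$ into two parts, estimating one by the uncertainty relation itself and the other by hypercontractivity.

Set $L=\ln(1/\varepsilon)>13.1$ and $\beta=2\ln2$. For $r>0$ let

$$\ell(r)=\ln(1+r),\qquad V(r)=\ln(1+r/\varepsilon),\qquad\omega(r)=\ell+\frac{(1+r)\,\ell^2}{Lr},$$

all extended by zero at $r=0$. Concavity of the logarithm gives

$$V-\ell=\ln\Big[1+(\varepsilon^{-1}-1)\frac r{1+r}\Big]\ge\frac{Lr}{1+r},$$

which is equivalent to $1/V+1/\omega\le1/\ell$. For any splitting $u=w+z$, the Schwarz inequality then yields, pointwise,

$$\ell(|u|)\,|u|^2\le V(|u|)\,|w|^2+\omega(|u|)\,|z|^2. \tag{18}$$

The same holds for $Wu=Ww+Wz$. We have $\mathrm Ee^{2V(|u|)}\le4$, and likewise for $Wu$. The Gibbs inequality and $D(w)\ge0$ therefore give

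$$\mathrm E\,V(|u|)|w|^2+\mathrm E\,V(|Wu|)|Ww|^2\le(w,(N+\beta)w). \tag{19}$$

For the other part we use the representation

$$\omega(r)=\int_1^\infty\frac{ds}s\,\frac r{r+s}\left[1+\frac{2(s-1)\ln(s-1)}{Ls}\right]. \tag{20}$$

It follows by partial fractions in $t=s-1$ from

$$\int_0^\infty\frac{\ln t\;dt}{(t+1)(t+1+r)}=\frac{\ell^2}{2r},\qquad\int_0^\infty\frac{\ln t\;dt}{(t+1)^2}=0 .$$

The bracket in Eq. (20) is positive, because $t\ln t\ge-1/e$.

Let $B=\varepsilon3^N$. The Schwarz and Nelson inequalities give $\mathrm E|u||\zeta|^2\le(\zeta,B\zeta)$. Minimizing over a complex number $\zeta$ shows that $r|z|^2/(r+s)\le|z-\zeta|^2+r|\zeta|^2/s$. Choosing the function $\zeta=s(s+B)^{-1}z$, we obtain

$$\mathrm E\,\frac{|u|\,|z|^2}{|u|+s}\le\|z-\zeta\|^2+\frac{(\zeta,B\zeta)}s=\Big(z,\frac B{B+s}z\Big).$$

Integration according to Eq. (20) gives

$$\mathrm E\,\omega(|u|)|z|^2\le(z,\omega(B)z). \tag{21}$$

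This is Löwner's operator-monotonicity argument, and Eq. (21) is akin to Feissner's higher-order logarithmic Sobolev inequalities [14]. As $W$ is unitary and commutes with $B$, the same bound holds for $\mathrm E\,\omega(|Wu|)|Wz|^2$.

Write $r_k=\varepsilon3^k$ and $\omega_k=\omega(r_k)$, and choose $w_k=2\omega_ku_k/(k+\beta+2\omega_k)$. Then $(w,Nw)<\infty$, and Eqs. (18), (19) and (21) combine into

$$T(u)+T(Wu)\le\sum_k\mu_k\|u_k\|^2,\qquad\frac1{\mu_k}=\frac1{k+\beta}+\frac1{2\omega_k}. \tag{22}$$

Suppose first that $r_k\le1$. By Eq. (20), $\omega(r)/r$ decreases from its initial value $1+1/L$, so that $\mu_k\le2\omega_k\le2.16\,r_k$. This is at most $175\varepsilon$ for $k\le4$, less than $1$ for $k=5,6$, and less than $3$ for $k\ge7$.

Suppose next that $r_k>1$, which forces $k>4$. Then $\ell(r_k)\le\ln(2r_k)\le(k-4)\ln3$. For $r\ge1$ we also have

$$(1+1/r)\,\ell(r)=\ln r+\ln(1+1/r)+\ell(r)/r\le\ln r+\beta .$$

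Since $L+\ln r_k=k\ln3$ and $2(\ln3)^2(4+\beta)<13.1<L$, we find

$$2\omega_k\le\frac{2\ell(r_k)}L\,(k\ln3+\beta)\le\frac{2(\ln3)^2}L(k-4)(k+\beta)\le\frac{(k-4)(k+\beta)}{4+\beta}.$$

This is equivalent to $\mu_k\le k-4$. In all cases $\mu_k\le(k-4)_++175\varepsilon$, and Eq. (17) follows.

The second step is to prove Eq. (7) for a Schwartz function $\Phi$ with $0<d\le10^{-6}$. Following Bianchi and Egnell [15], we expand about the nearest minimizer. Gaussian integration gives

$$|\langle g|G\rangle|^2=\frac{2^n\sqrt{\det A}}{\det(1+A)}\exp\left[-x_0\cdot A(1+A)^{-1}x_0-p_0\cdot(1+A)^{-1}p_0\right]. \tag{23}$$

When the parameters of $G$ leave every compact set, its overlap with each displaced copy of $g$ thus tends to zero. These copies span a dense subspace, so $G\to0$ weakly. The supremum in Eq. (6) is therefore attained, and by invariance we may assume that it is attained at $g$. Then

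$$\Phi\propto g\,(1+u),\qquad u_0=0,\qquad\varepsilon^2=\|u\|^2=\frac{d^2}{1-d^2}.$$

Stationarity of the overlap with respect to $x_0$ and $p_0$ gives $u_1=0$. Stationarity with respect to $A$ gives $\operatorname{Re}u_2=0$.

We need the following bound, valid for every complex number $u$:

$$0\le h(u)\equiv|1+u|^2\ln|1+u|^2-|1+u|^2+1\le2(\operatorname{Re}u)^2+2|u|^2\ln(1+|u|). \tag{24}$$

The lower bound is the inequality $m\ln m\ge m-1$. For the upper bound, put $r=|u|$, $c=\operatorname{Re}u$ and $R=|1+tu|^2\le(1+tr)^2$. The function $t\mapsto h(tu)$ vanishes to second order at $0$ and has an absolutely continuous derivative. Moreover,

$$\partial_t^2h(tu)=4c^2+2r^2\ln R+4(r^2-c^2)\Big(1-\frac1R\Big)\le4c^2+4r^2\Big[\ln(1+tr)+1-\frac1{(1+tr)^2}\Big].$$

Integrating against $1-t$ over $[0,1]$ gives

$$h(u)\le2c^2+2r^2\ell(r)+\chi(r),\qquad\chi(r)=(4r+6)\ell(r)-6r-r^2 .$$

Since $\chi(0)=\chi'(0)=0$ and $\chi''=-2r^2/(1+r)^2$, we have $\chi\le0$, which proves Eq. (24).

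The inequality $m\ln m\ge m-1$ also gives $\operatorname{Ent}|1+u|^2\le\mathrm Eh(u)$. Applying Eq. (24) to $u$ and to $Wu$, we obtain

$$D(1+u)\ge Q(u)-2T(u)-2T(Wu), \tag{25}$$

where

$$\begin{aligned}Q(u)&=2(u,Nu)-2\|\operatorname{Re}u\|^2-2\|\operatorname{Re}Wu\|^2\\&=\sum_{k\ \rm odd}(2k-2)\|u_k\|^2+\sum_{k\ \rm even}\Big[(2k-4)\|\operatorname{Re}u_k\|^2+2k\|\operatorname{Im}u_k\|^2\Big].\end{aligned} \tag{26}$$

Because $u_0=u_1=\operatorname{Re}u_2=0$,

$$Q(u)\ge\sum_k\big[4+2(k-4)_+\big]\|u_k\|^2. \tag{27}$$

Equations (17), (25) and (27) give $D(1+u)\ge(4-350\varepsilon)\varepsilon^2$. Dividing by $1+\varepsilon^2$ and using $\varepsilon\le1.01\,d$, we arrive at $\delta\ge4d^2(1-100d)$.

The third step treats $d>10^{-6}$ when $F$ is a polynomial. We drive the state continuously to a Gaussian and stop it on the way. Reduction to the local case by a continuous flow is an idea of Refs. [11,16]. Our flow is, up to a dilation, a continuous measurement of position. It is a form of Eldan's stochastic localization, which was applied to the logarithmic Sobolev deficit in Ref. [17]. The property we need is

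$$D(F)\ge\mathrm E_y\,D\big(F(c\,\cdot+\sigma y)\big),\qquad c^2+\sigma^2=1, \tag{28}$$

where $y$ has the density $g^2$. This is the entropic counterpart of the monotonicity of the Hausdorff-Young flows of Janson [18] and of Qiu and Xiong [19]. We derive it directly.

Let $\Psi(x,y)=F(cx+\sigma y)$ and $\Theta=W_x\Psi$, where subscripts indicate the variable acted upon. Rotations of $\mathbb R^{2n}$ preserve the Gaussian measure and commute with $N_x+N_y$. Hence $D(\Psi)=D(F)$. The definition of $\operatorname{Ent}$, the unitarity of $W_x$ and $W_y$, and convexity give

$$\begin{aligned}\operatorname{Ent}|\Psi|^2&=\mathrm E_y\operatorname{Ent}_x|\Psi|^2+\operatorname{Ent}_y\mathrm E_x|\Theta|^2\le\mathrm E_y\operatorname{Ent}_x|\Psi|^2+\mathrm E_x\operatorname{Ent}_y|\Theta|^2,\\ \operatorname{Ent}|W_y\Theta|^2&=\mathrm E_x\operatorname{Ent}_y|W_y\Theta|^2+\operatorname{Ent}_x\mathrm E_y|\Theta|^2\le\mathrm E_x\operatorname{Ent}_y|W_y\Theta|^2+\mathrm E_y\operatorname{Ent}_x|\Theta|^2.\end{aligned}$$

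Since $(\Psi,N_y\Psi)=(\Theta,N_y\Theta)$, it follows that $D(\Psi)\ge\mathrm E_yD_x(\Psi)+\mathrm E_xD_y(\Theta)$. The last term is nonnegative, which proves Eq. (28).

Now let $\|F\|=1$, let $Z_t$ be a Brownian motion in $\mathbb R^n$ starting at $0$ with variance $t/2$ in each coordinate, and set

$$F^{(t)}(x)=F\big(\sqrt{1-t}\,x+Z_t\big),\qquad0\le t\le1.$$

This is a continuous path in a finite-dimensional space of polynomials, and almost surely it avoids the zero polynomial. The squared norm $\|F^{(t)}\|^2$ is the conditional expectation of $|F(Z_1)|^2$ given the past, so it is a martingale of mean one. For $s<t$ we have $F^{(t)}=F^{(s)}(c\,\cdot+\sigma y)$, with $c^2=(1-t)/(1-s)$ and $y=(Z_t-Z_s)/\sqrt{t-s}$. By Eq. (28), $D(F^{(t)})$ is a continuous nonnegative supermartingale.

The distance $d[gF^{(t)}/\|F^{(t)}\|]$ is continuous in $t$ and vanishes at $t=1$, where $F^{(1)}$ is constant. It therefore equals $d_*=10^{-6}$ at a first time $\tau<1$. Writing $\mathbb E$ for the average over paths, we conclude from optional stopping and the second step that

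$$\delta[gF]\ge\mathbb E\,D(F^{(\tau)})\ge4d_*^2(1-100d_*)\,\mathbb E\|F^{(\tau)}\|^2=4d_*^2(1-100d_*). \tag{29}$$

The fourth step extends Eq. (7) to all packets with finite entropies, including those of infinite variance. The function $Y(t)=t^2(2+|\ln t|)$ is convex and increasing, and $Y(2t)\le6Y(t)$. Our hypothesis says that $\Phi$ and $\tilde\Phi$ belong to the Orlicz space $L^Y$. Under this doubling condition, translations are continuous in $L^Y$, and norm convergence $\Phi_j\to\Phi$ is equivalent to $\int Y(|\Phi_j-\Phi|)\to0$ [20]. Such convergence implies convergence in $L^2$, and hence convergence of $d$. It also implies convergence of the entropy integral, by generalized dominated convergence and the bound

$$|\Phi_j|^2\big|\ln|\Phi_j|^2\big|\le6Y(|\Phi|)+6Y(|\Phi_j-\Phi|).$$

It thus suffices to approximate $\Phi$ by polynomials times $g$, in the $L^Y$ norms of both representations. Each of the operators $e^{-\eta X^2}$ and $e^{-\eta P^2}$ acts in one representation as multiplication by a factor at most one, and in the other as convolution with a Gaussian probability density. Each is therefore a contraction in both norms and tends strongly to the identity as $\eta\to0$. Their product maps $\Phi$ to a Schwartz function. The Hermite expansion of a Schwartz function converges in the Schwartz topology, and hence in both norms. After normalizing the approximants, we obtain (I).

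We turn to (III). With $s=1/\alpha$, a dilation turns $\phi_\alpha$ into a multiple of

$$\psi_s(x)=(1+s|x|^2)^{-1/(2s)}=\exp\Big[-\frac12\int_0^{|x|^2}\frac{dt}{1+st}\Big].$$

Differentiation shows that $0\le\partial_s\psi_s\le\frac14|x|^4\psi_s$ and $|\partial_s\nabla\psi_s|\le(|x|^3+\frac14|x|^5)\psi_s$. For small $s$ we have $\psi_s\le\psi_{1/(n+6)}$, so dominated convergence gives

$$\frac{e^{|x|^2/2}\psi_s-1}s\ \longrightarrow\ v=\frac{|x|^4}4 \tag{30}$$

in the norm $(F,(N+1)F)^{1/2}$. Here $v=v_0+v_2+v_4$ is real. In terms of the monic Hermite polynomials of the standard normal variables $y_i=\sqrt2x_i$,

$$16v_4=\sum_i\mathrm{He}_4(y_i)+2\sum_{i<j}\mathrm{He}_2(y_i)\mathrm{He}_2(y_j),\qquad\|v_4\|^2=\frac{24n+8n(n-1)}{256}=\frac{n(n+2)}{32}. \tag{31}$$

Write $\psi_s\propto g(1+u)$ with $\mathrm Eu=0$. Then $u/s\to v_2+v_4$, and $\operatorname{Ent}|1+u|^2=\mathrm Eh(u)+O(s^4)$. The same statements hold after applying $W$. Since $h\ge0$ and $h(u)=2(\operatorname{Re}u)^2+O(|u|^3)$ near zero, Fatou's lemma gives

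$$\limsup_{\alpha\to\infty}\alpha^2\delta[\phi_\alpha]\le Q(v_2+v_4)=4\|v_4\|^2. \tag{32}$$

On the other hand, the normalized $\psi_s$ lies within trace distance $O(s)$ of $g$, and hence so does its nearest Gaussian $G$. By Eq. (23), the parameters $A-1$, $x_0$ and $p_0$ of $G$ are $O(s)$. To first order in these parameters $G/g$ is a quadratic polynomial, so $\|(G/g)_4\|=O(s^2)$. Projecting the difference in Eq. (6) onto the level $N=4$, we obtain

$$\liminf_{\alpha\to\infty}\alpha^2d[\phi_\alpha]^2\ge\|v_4\|^2. \tag{33}$$

As $d[\phi_\alpha]\to0$, Eq. (7) gives $\delta\ge(4-o(1))d^2$. Together with Eqs. (31)-(33), this proves (III). In particular, the total entropy plotted in Ref. [5] is $1+\ln\pi+3/(8\alpha^2)+o(\alpha^{-2})$.

The proof of (I) also covers a density matrix $\rho$ whose position and momentum entropy integrals converge absolutely. With $d^2=1-\sup_G\langle G|\rho|G\rangle$ and $d_*$ as before, the result is

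$$\delta[\rho]\ge2d_*^2\,(1-200\,d_*). \tag{34}$$

To see this, represent $\rho=\sum_j|\Phi_j\rangle\langle\Phi_j|$ by the vector-valued packet $(\Phi_j)$ and read $|\cdot|$ as the Euclidean norm. Truncation to finitely many components converges in the norms of the fourth step. Equation (16) persists by the subadditivity of $\operatorname{Ent}$, and Nelson's inequality persists by the triangle inequality. The first and third steps are then unchanged.

In the second step, $1+u$ becomes $e+u$, where $e$ is a constant unit vector and $\mathrm Eu=0$, and $\operatorname{Re}u$ becomes $\operatorname{Re}(\bar e\cdot u)$. The component of $u$ along $e$ obeys the same stationarity conditions as before. The components orthogonal to $e$ enter $Q$ with the coefficients $2k\ge2+2(k-4)_+$, $k\ge1$. Thus the leading 4 in Eq. (27) is replaced by 2, which gives Eq. (34). This coefficient is also optimal. A thermal state with mean occupation $\bar m$ per mode has $\delta=n\ln(1+2\bar m)$ and $d^2=1-(1+\bar m)^{-n}$, so that $\delta/d^2\to2$ as $\bar m\to0$.

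In conclusion, every sequence of states whose entropy excess $\delta$ tends to zero approaches the Gaussian family (5) in trace distance, even if the dimension grows along the sequence. Non-Gaussian saturation of the kind found in Ref. [6] is therefore possible only after division by $n$. The power-law packets of Ref. [5] approach the bound strictly monotonically. To leading order, they are as far from the Gaussians as any wave packet with the same entropy excess can be.

The global constant in Eq. (8) is very small. We have not tried to optimize it, and its best value remains unknown. It would also be of interest to find a counterpart of Eq. (7) for the Rényi and Tsallis entropies that is uniform in both the dimension and the entropic index, since this would join the present result to that of Ref. [7].
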